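\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\eop}{~~~$\square$}

\begin{document}
\title{The Undecidability of Link Amalgamation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given several links with named components, we ask whether one link in
3-dimensional space has all of them as sublinks. We show that no algorithm
decides this question. It is undecidable already for four links, three of
which are fixed in advance. It is also undecidable when every sublink with
31 components is prescribed and the prescriptions agree wherever they
overlap. In both cases the total number of components can be fixed, and both
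results persist when isotopy is weakened to concordance or to link homotopy.
It follows that no computable function bounds the number of crossings needed
to draw a link with prescribed sublinks. The proofs encode Hilbert's tenth
problem in links made of chains of unknotted rings.
\end{abstract}

\section{Introduction}\label{intro}
Hass, Lagarias and Pippenger \cite{HLP} proved that recognizing the unknot
and recognizing a split link are in {\bf NP}. They ended by noting that no
lower bounds were known for these problems, and that many other questions
about knots had no complexity bounds at all. This paper concerns an elementary
question about classical links for which no such bound can exist: do several
given links fit together into one?

Throughout, a {\em link} is a finite family of disjoint, smooth, oriented
simple closed curves in $\RR^3$. Its components are indexed by a finite set,
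and isotopies respect indices and orientations. If $S$ is a set of indices,
then $L|S$ is the {\em sublink} of $L$ formed by the components with indices
in $S$. A link is presented to an algorithm as a link diagram.

Let $L_1,\ldots,L_m$ be links with index sets $S_1,\ldots,S_m$, which may
overlap. An {\em amalgam} of these links is a link $L$, indexed by
$S_1\cup\cdots\cup S_m$, such that $L|S_i$ is isotopic to $L_i$ for every $i$.

\begin{tabbing}
{\em Problem:} AMALGAMATION PROBLEM \\
{\em Instance:} Diagrams of links $L_1,\ldots,L_m$ with indexed components. \\
{\em Question:} Do $L_1,\ldots,L_m$ have an amalgam?
\end{tabbing}

A necessary condition is that the links be {\em compatible}, meaning that
$L_i$ and $L_j$ have isotopic sublinks on $S_i\cap S_j$ for all $i$ and $j$.
This condition can be tested, since isotopy of links is decidable. For $m=2$
it is also sufficient: move the two copies of the common sublink into the
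same position, and perturb the other components until they are disjoint.
Our main result is that four links already behave quite differently.

\begin{theorem}\label{four}
The {\sc amalgamation problem} is undecidable. It is undecidable even for
$m=4$, with three of the links and the index set of the remaining link fixed.
\end{theorem}

One might expect the problem to become easier when the prescribed sublinks are
small and all of them are given. Call a family of links a {\em $k$-deck} on a
set $I$ if it is compatible and contains one link for each $k$-element subset
of $I$. Every 2-deck has an amalgam. Indeed, two links with the same component
knots differ by crossing changes between distinct components, so the pairs of
components can be corrected one at a time.

\begin{tabbing}
{\em Problem:} $k$-DECK PROBLEM \\
{\em Instance:} Diagrams of the links in a $k$-deck on $\{1,\ldots,n\}$. \\
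{\em Question:} Are these the $k$-component sublinks of some $n$-component link?
\end{tabbing}

\begin{theorem}\label{deck}
The {\sc 31-deck problem} is undecidable, even for one fixed value of $n$.
\end{theorem}

The difficulty does not come from the knotting of individual components. Two
links are {\em link-homotopic} if they are related by isotopies and by crossing
changes in which a component passes through itself. For an equivalence
relation $\sim$ on links, an {\em amalgam up to $\sim$} is a link $L$ with
$L|S_i\sim L_i$ for every $i$.

\begin{theorem}\label{robust}
Theorems~\ref{four} and~\ref{deck} hold for amalgams up to any equivalence
relation that is implied by isotopy and implies link homotopy. In particular
they hold up to smooth concordance and up to link homotopy.
\end{theorem}

A proposed amalgam can be checked by an algorithm. Undecidability therefore
says something about how large amalgams must be.

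\begin{corollary}\label{size}
There is no computable function $\beta$ such that any four links that have an
amalgam, and are drawn with $c$ crossings in all, have an amalgam with at most
$\beta(c)$ crossings.
\end{corollary}

The proofs use links that look like chain mail. Fix a small link $T$, draw a
graph in its complement, and replace each vertex by a circle and each edge by
a ring through two circles. The edges then represent elements of the
fundamental group of the complement of $T$. Prescribing a sublink that contains
a closed chain imposes an equation on these elements. If the sublink omits
part of $T$, the equation is imposed only in a quotient group. Equations of
these two kinds together can express multiplication of integers.

The geometric task is to pass from a solution of the equations to a link whose
sublinks have exactly the prescribed isotopy types. The solution may be
enormous, and its edges become badly entangled. We arrange that each
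entanglement is visible in only one prescribed sublink, where it can be removed
without disturbing the others.

These results concern the existence of a link. They give no lower bound for
the unknotting, splitting or equivalence problems of \cite{HLP}, in which the
link is given.

\section{Historical Background}\label{history}
The classical recognition problems for links are decidable. Work of Haken,
Hemion and Matveev gives an algorithm for link equivalence \cite{Matveev};
see \cite{FMQS} for a version that allows colors and orientations. Habegger and
Lin \cite{HL} gave an algorithm for link homotopy. Since \cite{HLP}, Lackenby
has shown that unknot recognition is in {\bf co-NP} \cite{Lac21} and that
recognition of any fixed link is in {\bf NP} \cite{Lac26}.

On the side of lower bounds, Lackenby \cite{Lac17} proved that it is
{\bf NP}-hard to decide whether one link is a sublink of another. His reduction
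also turns a graph into a link. Koenig and Tsvietkova \cite{KT} and de Mesmay,
Rieck, Sedgwick and Tancer \cite{dMRST} proved {\bf NP}-hardness for finding
trivial sublinks and for the unlinking number. The familiar unsolvability
theorems of knot theory concern higher dimensions \cite{NW,GGS}.

The construction of links with prescribed sublinks goes back to Brunn
\cite{Brunn} in 1892. He asked which patterns of split and non-split sublinks
can occur. By work of Brunn, Debrunner \cite{Deb} and Kanenobu \cite{Kan}, every
pattern satisfying the evident necessary condition does occur; see \cite{Dug}
for the history. Theorems~\ref{four} and~\ref{deck} show that there is no
effective analogue when the isotopy types of the sublinks are prescribed.
A parallel line of work prescribes the knots and links inside a spatial graph;
see Kinoshita \cite{Kin} and Taniyama and Yasuhara \cite{TY}.

We use three ideas from earlier work. B\"uchi and Senger \cite{BS} found that
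commutation of words, combined with counting letters, can express
multiplication, and Ciobanu and Garreta \cite{CG} developed this for groups.
Section~\ref{eqns} adapts their idea. Sliding split pieces of a link around
loops is a standard operation in the theory of motion groups \cite{Gol81}.
Finally, our obstruction comes from Milnor's link groups \cite{Mil}.

\section{Links and Milnor Groups}\label{groups}
Meridians are oriented to link their component positively, so the meridians of
one component of a link $L$ form a conjugacy class in $\pi_1(\RR^3-L)$. The
{\em Milnor group} $M(L)$ is the quotient of this group by the relations that
any two meridians of the same component commute. The group $M(L|S)$ is obtained
from $M(L)$ by killing the meridians of the components outside $S$. Each such
component determines a conjugacy class in $M(L|S)$.

\begin{theorem}[Milnor \cite{Mil}]\label{milnor}
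If $L$ and $L'$ are link-homotopic, there is an isomorphism $M(L)\to M(L')$
taking the meridians of each component to those of the corresponding component.
For every $S$, the induced isomorphism $M(L|S)\to M(L'|S)$ respects the
conjugacy classes determined by the components outside $S$.
\end{theorem}

We now fix the link $T$. Let $H=H_a\cup H_b$ be a Hopf link, and let $\nu$ be an
unknotted solid torus in a ball disjoint from $H$. Let $E_1\cup E_2\subset\nu$
be the untwisted Bing double of the core of $\nu$. This means that $E_1$, $E_2$
and a meridian of $\nu$ form the Borromean rings. Set
$$
T=H\cup E_1\cup E_2 .
$$
Thus $T$ is the split union of a Hopf link and two unknots, and each $E_j$
bounds a disk in $\nu$. The group of $T$ is
$\langle a,b\mid ab=ba\rangle*\langle e_1\rangle*\langle e_2\rangle$, where the
four {\em standard generators} are meridians. A meridian $e$ of $\nu$ is
conjugate to $[e_1,e_2]^{\pm1}$.

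Let $K$ be the split union of a sublink of $H$ and some unknots. Every sublink
of $T$ has this form. An automorphism of $M(K)$ is {\em special} if it takes
each standard generator to a conjugate of itself.

Let $R(K)$ be the ring with one letter for each standard generator, subject to
two kinds of relation: a monomial with a repeated letter is zero, and the
letters of $a$ and $b$ commute. As an abelian group it is free on the monomials
without repeated letters, taken up to this commutation. Sending a generator
with letter $\xi$ to $1+\xi$ defines a homomorphism
$$
\mu: M(K)\to R(K)^\times .
$$
The relations of $M(K)$ are respected because the ideal generated by $\xi$ has
square zero.

The next lemma is Milnor's calculation for trivial links, with a Hopf link
allowed as well. Let $K\sqcup O$ be the split union of $K$ and an unknot. The
meridians of $O$ generate an abelian normal subgroup $A$ of $M(K\sqcup O)$, so
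the quotient $M(K)$ acts on them by conjugation. We write this action as
$g\cdot p$.

\begin{lemma}\label{free}
The group $M(K)$ acts freely and transitively on the set of meridians of $O$ in
$M(K\sqcup O)$.
\end{lemma}
\paragraph{Proof.}
Transitivity is clear. Write $A$ additively, and let $x$ be a standard generator
of $M(K)$. For $z\in A$ and $g\in M(K)$, the element $g(x-1)\cdot z$ lies in the
normal closure of $x$, which is abelian. Hence $(x-1)g(x-1)\cdot z=0$. It follows
that $A$ is an $R(K)$-module on which $g$ acts as $\mu(g)$. It is generated by the
standard meridian $p$ of $O$.

Let $\omega$ be the letter of $p$. If $r=\sum n_g\mu(g)$ is any element of $R(K)$,
then
$$
\mu(r\cdot p)=1+\sum n_g\,\mu(g)\,\omega\,\mu(g)^{-1},
$$
and the terms that end in $\omega$ add up to $r\omega$. So $r\mapsto r\cdot p$ is
a bijection $R(K)\to A$, and $\mu$ is injective on $A$. Consequently, if $\mu$ is
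injective on $M(K)$, then the action on meridians is free and $\mu$ is injective
on $M(K\sqcup O)$.

When $K$ is a sublink of $H$, the group $M(K)$ is free abelian, and the linear
terms show that $\mu$ is injective. The lemma follows by induction on the number
of split unknots.\eop

\medskip
Let $\alpha,\beta,\eta_1,\eta_2$ be the letters of $a,b,e_1,e_2$. For $x\in M(T)$,
let $x_a,x_b,x_1,x_2$ and $x_{12}$ be the coefficients of
$\alpha,\beta,\eta_1,\eta_2$ and $\eta_1\eta_2$ in $\mu(x)$. The first four are
exponent sums, and
\begin{equation}\label{prod}
(xy)_{12}=x_{12}+y_{12}+x_1y_2 .
\end{equation}
Write $\bar x=(x_a,x_b)$ for the image of $x$ in $M(H)=\ZZ^2$.

\begin{lemma}\label{commute}
Suppose that $u,v\in M(T)$ commute, that $\bar u\ne0$, and that $u_2=0$. Then
$v_2=0$ and $v_{12}\,\bar u=u_{12}\,\bar v$.
\end{lemma}
\paragraph{Proof.}
Compare coefficients in $\mu(u)\mu(v)=\mu(v)\mu(u)$. Those of $\alpha\eta_2$ and
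$\beta\eta_2$ give $v_2\bar u=u_2\bar v=0$, so $v_2=0$. Since $u_2=v_2=0$, those
of $\alpha\eta_1\eta_2$ and $\beta\eta_1\eta_2$ give
$v_{12}\bar u=u_{12}\bar v$.\eop

\section{Equations}\label{eqns}
Put $W=\RR^3-(H\cup\nu)$ and $W'=\RR^3-H$. Then
$$
\Pi=\pi_1(W)=\langle a,b\mid ab=ba\rangle*\langle e\rangle ,
\qquad \pi_1(W')=\ZZ^2 .
$$
Inclusion induces homomorphisms $\Pi\to M(T)\to\ZZ^2$. We regard elements of
$\Pi$ as elements of $M(T)$ by the first map, and write $\bar x$ for the image in
$\ZZ^2$ as before.

A {\em system} consists of finitely many variables and finitely many equations
of the following three kinds.
\begin{enumerate}
\item {\em Constant equations} $x=c$, where $x$ is a variable and $c\in\Pi$.
\item {\em Strong equations} $r=1$, where $r$ is a word in the variables and their
inverses.
\item {\em Weak equations} $\bar r=0$, where $r$ is such a word.
\end{enumerate}
The {\em word} of an equation is $x$ in the first case and $r$ in the others.
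Words need not be reduced.

A {\em solution} assigns elements of $\Pi$ to the variables so that all the
equations hold. A {\em loose solution} assigns elements of $M(T)$ so that the
strong and weak equations hold, and so that for each constant equation $x=c$ the
value of $x$ is $\theta(c)$ for some special automorphism $\theta$. Different
constant equations may use different automorphisms.

Fix a recursively enumerable set $D$ of natural numbers that is not recursive.

\begin{lemma}\label{system}
There are systems $\Sigma_t$, for $t=0,1,2,\ldots$, that differ only in one
constant equation $z_0=a^t$ and have the following properties.
\begin{itemize}
\item[(1)] If $t\in D$, then $\Sigma_t$ has a solution.
\item[(2)] If $\Sigma_t$ has a loose solution, then $t\in D$.
\end{itemize}
\end{lemma}
\paragraph{Proof.}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is an
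integer polynomial with a parameter $t$ that has an integer zero exactly when
$t\in D$. Introduce unknowns for the intermediate steps in evaluating it. We
obtain integer unknowns $n_0,\ldots,n_\ell$ and a fixed list of equations of the
forms
$$
n_i=1,\qquad n_i+n_j=n_k,\qquad n_in_j=n_k,
$$
which has a solution with $n_0=t$ exactly when $t\in D$.

Take variables $\mathbf a,\mathbf b,\mathbf e,z_0,\ldots,z_\ell$, with the constant
equations
$$
\mathbf a=a,\qquad \mathbf b=b,\qquad \mathbf e=e,\qquad z_0=a^t .
$$
For words $x$ and $y$, let ${\rm Pow}(x,y)$ stand for a new variable $v$ together
with the equations
$$
[x,\mathbf a]=1,\qquad [x\mathbf e,v]=1,\qquad \overline{vy^{-1}}=0 .
$$
Include ${\rm Pow}(\mathbf a,z_i)$ for each $i$. For $n_i=1$ include the weak
equation with word $z_i\mathbf a^{-1}$, and for $n_i+n_j=n_k$ the weak equation with
word $z_iz_jz_k^{-1}$. For $n_in_j=n_k$ take a new variable $y$ and include
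\begin{equation}\label{mult}
{\rm Pow}(\mathbf b,y),\qquad {\rm Pow}(\mathbf{ab},z_jy),\qquad
{\rm Pow}(z_i\mathbf b,z_ky).
\end{equation}
This defines $\Sigma_t$.

(1) Given an integer solution, put $z_i=a^{n_i}$, and put $y=b^{n_j}$ in
(\ref{mult}). In every instance of ${\rm Pow}(x,y)$ we then have
$x\in\langle a,b\rangle$ and $\bar y=q\bar x$ for an integer $q$. The value
$v=(xe)^q$ satisfies its equations.

(2) We first show that in a loose solution
\begin{equation}\label{pow}
{\rm Pow}(x,y)\ \mbox{ and }\ \bar x\neq0\quad\mbox{imply}\quad \bar y\in\ZZ\bar x .
\end{equation}
The value of $\mathbf a$ is a conjugate of $a$, so $\bar{\mathbf a}=(1,0)$ and
$\mathbf a_2=\mathbf a_{12}=0$. Lemma~\ref{commute}, applied to $\mathbf a$ and $x$,
gives $x_2=x_{12}=0$. The value of $\mathbf e^{\pm1}$ is a commutator of a conjugate
of $e_1$ and a conjugate of $e_2$, so its exponent sums vanish and
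$\mathbf e_{12}=\pm1$. By (\ref{prod}), the element $u=x\mathbf e$ has
$\bar u=\bar x$, $u_2=0$ and $u_{12}=\pm1$. Lemma~\ref{commute} now gives
$\bar y=\bar v=\pm v_{12}\bar x$, which proves (\ref{pow}).

It follows that $\bar z_i=(n_i,0)$ for integers $n_i$. These satisfy $n_0=t$ and the
linear equations. In (\ref{mult}), the first two conditions give $\bar y=(0,n_j)$.
The third says that $(n_k,n_j)$ is a multiple of $(n_i,1)$, so $n_k=n_in_j$. Hence
$t\in D$.\eop

\section{Chain Links}\label{chains}
Let $\Lambda$ be a finite graph with vertex set $V$ and oriented edges. Multiple
edges are allowed, but loops are not. A {\em labeling} $w$ assigns an element of a
group to each edge. A function $g$ from $V$ to the group changes it into the
{\em gauge equivalent} labeling
$$
w^g(s)=g_u^{-1}\,w(s)\,g_v\qquad\mbox{for an edge $s$ from $u$ to $v$.}
$$
The {\em holonomy} around an oriented cycle is the product of its labels, inverted
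on the edges traversed backwards. It is defined up to conjugacy, and two labelings
of a cycle are gauge equivalent exactly when their holonomies are conjugate. Every
labeling of a forest is gauge equivalent to the constant labeling $1$.

Form an oriented handlebody $\sN$, possibly disconnected, with a ball $B_v$ for each
vertex and a 1-handle for each edge. The {\em chain link} $C\subset\sN$ has the
following components.
\begin{enumerate}
\item For each vertex $v$, a round circle $P_v$ in $B_v$.
\item For each edge $s$ from $u$ to $v$, a ring $Q_s$. It is the oriented band sum
of a meridian of $P_u$ and a meridian of $P_v$, along a band that runs once through
the handle of $s$.
\end{enumerate}
We draw $Q_s$ inside a ball $D_s$, made of the handle and two fingers reaching into
$B_u$ and $B_v$, and we take the balls $D_s$ to be disjoint. The components of $C$
are indexed by the vertices and edges of $\Lambda$. For a set $F$ of edges, let
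$\sN(F)$ be the union of all the $B_v$ and the handles of $F$. Let $C(F)$ consist of
all the $P_v$ and the rings of $F$.

Fix a ball $B\subset W$, which serves as base point. Fix an orientation-preserving
embedding $f^0$ of $\sN$ in the interior of $B$, and identify the $B_v$ with their
images, which we take to be round. A {\em placement} of $F$ is an embedding
$f:\sN(F)\to W$ that is the identity on each $B_v$. Isotopies of placements keep the
$B_v$ fixed. The core of each handle, closed up by a path in $B$, represents an
element of $\Pi$. These elements are the {\em labels} of the placement. The labels of
$f^0$ are all $1$.

Gauge transformations are realized by sliding the balls. Let $\sE$ be the space of
orientation-preserving embeddings of $\bigcup B_v$ in $W$. Recording the image and
the derivative at each center gives a homotopy equivalence from $\sE$ to the product
of ${\rm GL}_3^+(\RR)^V$ and the space of injections $V\to W$. The diagonals of $W^V$
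have codimension three, so
$$
\pi_1(\sE)=\Pi^V\times(\ZZ/2\ZZ)^V .
$$
For $g\in\Pi^V$, extend a loop of class $(g,0)$ to a compactly supported isotopy of
$W$, and let $h_g$ be the final diffeomorphism. By the parametrized isotopy extension
theorem \cite{Pal}, $h_g$ is well defined up to isotopy fixing the balls, and
$h_{gg'}$ is isotopic to $h_{g'}\circ h_g$. If $f$ has labels $w$, then $h_g\circ f$
has labels $w^g$.

Call a placement of a forest $F$ {\em regular} if it is isotopic to the restriction of
$h_g\circ f^0$ for some $g$. Every labeling of $F$ belongs to a regular placement, and
each $h_g$ takes regular placements to regular placements.

\begin{lemma}\label{regular}
Let $f$ and $f'$ be regular placements of a forest $F$.
\begin{itemize}
\item[(1)] If their labels are equal, they are isotopic in $W$.
\item[(2)] If their labels have equal images in $\ZZ^2$, they are isotopic in $W'$.
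\end{itemize}
\end{lemma}
\paragraph{Proof.}
(1) Let $f$ and $f'$ come from $g$ and $g'$. Since $1^g=1^{g'}$ on $F$, the function
$\gamma=g'g^{-1}$ is constant on each tree of $F$. Isolated vertices count as trees
here. As $h_{g'}$ is isotopic to $h_g\circ h_\gamma$, it suffices to choose $h_\gamma$
so that it fixes $f^0(\sN(F))$ pointwise.

Each component of $f^0(\sN(F))$ is a ball. Treat these balls one at a time. Shrink the
ball inside itself until it is very small. Translate it along a loop that represents
its value of $\gamma$ and avoids the other components. Then reverse the shrinking. The
ball returns to its original position pointwise. The derivative at the center of each
$B_v$ follows a path and then retraces it. So the resulting loop in $\sE$ has class
$(\gamma,0)$, and extending these motions to $W$ gives the required $h_\gamma$.

(2) The same construction can be made in $W'$. There $h_g$, extended by the identity,
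is a slide associated with the image of $g$ in $(\ZZ^2)^V$. Apply the argument of (1)
in $W'$.\eop

\medskip
The next lemma will be used for decks. A set $S$ of indices of $T\cup C$
{\em contains} a cycle of $\Lambda$ if it contains all the vertices and edges of the
cycle. Write $T\cap S$ for the part of $T$ indexed by $S$.

\begin{lemma}\label{shrink}
Let $f$ and $f'$ be placements of all the edges of $\Lambda$. The links
$(T\cup f(C))|S$ and $(T\cup f'(C))|S$ are isotopic in each of the following cases.
\begin{itemize}
\item[(1)] The set $S$ contains no cycle.
\item[(2)] The set $S$ contains exactly one cycle $\Delta$, and an
orientation-preserving diffeomorphism of $\RR^3$ fixes $T\cap S$ and takes $f$ to $f'$
on the balls and handles of $\Delta$.
\end{itemize}
\end{lemma}
\paragraph{Proof.}
The link $C|S$ lies in the union of the balls $B_v$ and $D_s$ with $v,s\in S$. This
union is a thickening of the incidence graph of these vertices and edges. In case (1)
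its components are balls. The link in question is then the split union of $T\cap S$
and links that do not depend on the placement.

In case (2) one component is a solid torus and the others are balls. An isotopy inside
the solid torus, chosen without reference to the placement, moves its part of $C|S$
into the balls and handles of $\Delta$. The given diffeomorphism matches these parts,
together with $T\cap S$. The balls contribute the same split summands to both
links.\eop

\section{Amalgamation Criteria}\label{criteria}
We give a sufficient condition and a necessary condition for chain links to have an
amalgam. Both are stated in terms of labelings.

Suppose the edges of $\Lambda$ are partitioned into {\em classes}, each of which is a
forest. A placement of a union of classes is {\em regular} if its restriction to each
class is regular. This puts no condition on how different classes are entangled.
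A regular placement with given labels can be drawn by an algorithm. For each class,
drag the balls along polygonal loops, carrying the handles with them. Then make the
handles thin and put the different classes in general position.

Let $F_1,\ldots,F_m$ be unions of classes, called {\em blocks}, such that
\begin{equation}\label{private}
\mbox{\em two distinct classes lie together in at most one block.}
\end{equation}
For each block let $W_i$ be either $W$ or $W'$.

\begin{theorem}\label{sufficient}
For each $i$, let $f_i$ be a regular placement of $F_i$, with labels $c_i$. Suppose that
$\Lambda$ has a labeling $w$ in $\Pi$ whose restriction to each $F_i$ is gauge
equivalent to $c_i$ after both are mapped to $\pi_1(W_i)$. Then there is a placement $f$
of all the edges such that, for each $i$, some compactly supported diffeomorphism of
$W_i$ takes $f|\sN(F_i)$ to $f_i$.
\end{theorem}
\paragraph{Proof.}
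Start with a regular placement $f$ that has labels $w$. We correct the blocks one at a
time, treating thin handles as framed arcs.

Fix $i$. Since $\Pi\to\pi_1(W_i)$ is onto, there is $g\in\Pi^V$ such that $w^g$ and $c_i$
agree in $\pi_1(W_i)$. By Lemma~\ref{regular}, on each class in $F_i$ the placements $f$
and $h_g^{-1}\circ f_i$ are isotopic in $W_i$. Run these isotopies at the same time. After
a small perturbation, arcs of different classes meet only at finitely many moments, at
each of which one arc passes transversely through another. Thus $f|\sN(F_i)$ can be
turned into $h_g^{-1}\circ f_i$ by isotopies in $W_i$ and finitely many crossing changes
between handles of different classes.

Pull each crossing change back through the isotopies that precede it. It then becomes a
{\em finger move}: one handle is pushed along an arc in $W_i$ and across the other handle.
The solid torus $\nu$ and the handles outside $F_i$ are neighborhoods of curves, so the
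guiding arc can be chosen to miss them. We can therefore perform these finger moves, in
order, on the whole placement $f$ inside $W$. Afterwards $f|\sN(F_i)$ is isotopic in $W_i$
to $h_g^{-1}\circ f_i$, which gives the required diffeomorphism for this block.

Now consider a set of edges that does not contain both edges involved in one of the finger
moves. On this set the move either does nothing or is an isotopy in $W$, since the finger
can be retracted. This applies to every class. By (\ref{private}) it also applies to every
block other than $F_i$. Hence $f$ is still regular, its labels are still $w$, and the blocks
already corrected remain correct.\eop

\medskip
For the converse we must read labels from an arbitrary link, which need not look like a
chain link. Let $L$ have the same index set as $T\cup C$. Let $K$ be a sublink of $T$, and let
$\Lambda'$ be a subgraph of $\Lambda$. Say that $L$ is {\em modeled on} a placement $f$
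{\em over} $(K,\Lambda')$ if its sublink indexed by $K$ and the vertices and edges of
$\Lambda'$ is link-homotopic to the link with these indices given by $K$ and $f$.

\begin{theorem}\label{necessary}
Suppose that $\Lambda$ has at least one edge, and that for each edge $s$, taken with its two
ends, $L$ is modeled on some placement over $(T,s)$. Then $\Lambda$ has a labeling $w$ in $M(T)$
with the following property. Whenever $L$ is modeled over $(K,\Lambda')$ on a placement with
labels $c$, the image of $w$ in $M(K)$ is gauge equivalent on $\Lambda'$ to $\theta\circ c$, for
some special automorphism $\theta$ of $M(K)$.
\end{theorem}
\paragraph{Proof.}
The link $L|T$ is link-homotopic to $T$. Use Theorem~\ref{milnor} to identify $M(L|T)$ with
$M(T)$, and hence $M(L|K)$ with $M(K)$. For each vertex $v$ choose a meridian $p_v\in M(L)$ of the
component with index $v$. For each edge $s$ choose an element $q_s$ of $M(L|(T\cup V))$ in the
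conjugacy class of the component with index $s$.

Let $s$ run from $u$ to $v$. In a placement with labels $c$, let $p_u^0$ and $p_v^0$ be meridians
whose tails lie in $B$. The ring $Q_s$ is a band sum, so it has a representative that becomes
\begin{equation}\label{ring}
p_u^0\ \mbox{ in } M(T\sqcup P_u),\qquad c(s)\cdot p_v^0\ \mbox{ in } M(T\sqcup P_v).
\end{equation}
By the hypothesis and Theorem~\ref{milnor}, the images of $q_s$ in $M(L|(T\cup u))$ and
$M(L|(T\cup v))$ are therefore meridians of the components $u$ and $v$. By Lemma~\ref{free}, they
equal $x\cdot p_u$ and $y\cdot p_v$ for unique $x,y\in M(T)$. Define
$$
w(s)=x^{-1}y .
$$
Conjugating $q_s$ multiplies $x$ and $y$ on the left by the same element, and so does not change
$w(s)$. Changing the meridians $p_v$ changes $w$ by a gauge transformation.

The same recipe, with $K$ in place of $T$, gives the image of $w$ in $M(K)$. On $\Lambda'$ it uses
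only the sublink indexed by $K$ and $\Lambda'$, and only the structure preserved by the isomorphisms
of Theorem~\ref{milnor}. By (\ref{ring}), applying it to a placement with labels $c$ returns $c$, up
to gauge. The isomorphism from the model to the sublink of $L$ induces an automorphism $\theta$ of
$M(K)$. It takes meridians to meridians and so is special. This proves the theorem.\eop

\section{Prescribing Four Sublinks}\label{foursec}
We turn the system $\Sigma_t$ into a graph $\Lambda$, which does not depend on $t$. For each occurrence
$o$ of a variable in the word of an equation, take two vertices $o^-$ and $o^+$. There are three kinds
of edge.
\begin{enumerate}
\item A {\em letter edge} runs from $o^-$ to $o^+$ for each occurrence $o$.
\item Read each word, traversing its letter edges forwards or backwards according to their exponents.
A {\em corner edge} joins the end of each traversal to the start of the next, cyclically. Each
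equation thus has a cycle, and these cycles are disjoint.
\item List the occurrences of each variable as $o_1,o_2,\ldots$. {\em Rungs} join $o_j^-$ to
$o_{j+1}^-$ and $o_j^+$ to $o_{j+1}^+$.
\end{enumerate}
Call a letter or corner edge {\em weak} if it comes from a weak equation. We use five classes and four
blocks, as follows.
\begin{center}
\begin{tabular}{l|cccc}
Class & $F_1$ & $F_2$ & $F_3$ & $F_4$\\ \hline
rungs & $\bullet$ & $\bullet$ & & \\
corner edges, not weak & $\bullet$ & & $\bullet$ & \\
corner edges, weak & $\bullet$ & & & $\bullet$\\
letter edges, not weak & & $\bullet$ & $\bullet$ & \\
letter edges, weak & & $\bullet$ & & $\bullet$
\end{tabular}
\end{center}
The rungs form disjoint paths and each other class is a matching, so the classes are forests. The table
shows that (\ref{private}) holds. Put $W_1=W_2=W_3=W$ and $W_4=W'$.

Let $f_1$, $f_2$ and $f_4$ be restrictions of $f^0$. Let $f_3$ be a regular placement of $F_3$ with label
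$c$ on the letter edge of each constant equation $x=c$, and label $1$ elsewhere. Define
$$
L_i=T\cup f_i(C(F_i))\quad(i=1,2,3),\qquad L_4=H\cup f_4(C(F_4)).
$$
Only $L_3$ depends on $t$. Its index set is fixed, and a diagram of it can be computed from $t$.

\begin{theorem}\label{fourgap}
If $t\in D$, then $L_1,L_2,L_3,L_4$ have an amalgam. If they have an amalgam up to link homotopy, then
$t\in D$.
\end{theorem}
\paragraph{Proof.}
Let $t\in D$, and take a solution of $\Sigma_t$. Label each letter edge by the value of its variable, and
all other edges by $1$. We check that this labeling $w$ satisfies the hypothesis of
Theorem~\ref{sufficient}.

On $F_1$ it is trivial. On $F_2$ it becomes trivial under the gauge transformation that is $1$ at $o^-$ and
the inverse of the value of the variable at $o^+$. The blocks $F_3$ and $F_4$ consist of the cycles of the
equations, and the holonomy of $w$ around such a cycle is the value of its word. This agrees with the
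holonomy of $f_3$ in $\Pi$, or with that of $f_4$ in $\ZZ^2$.

Let $f$ be the placement given by the theorem. A compactly supported diffeomorphism of $W$ extends to
$\RR^3$ fixing $T$, and one of $W'$ extends to $\RR^3$ fixing $H$. These extensions preserve orientation.
Hence $T\cup f(C)$ is an amalgam.

Conversely, let $L$ be an amalgam up to link homotopy. Every edge lies in $F_1$ or $F_2$, so
Theorem~\ref{necessary} gives a labeling $w$ in $M(T)$. After a gauge transformation we may assume that
$w=1$ on $F_1$, that is, on all rungs and corner edges. Two consecutive occurrences of a variable form a
square in $F_2$ with two rungs, and this square has trivial holonomy. So all occurrences of a variable have
the same label, which we take as its value.

The cycles of $F_3$ show that the strong equations hold. They also show that for each constant equation
$x=c$ the value of $x$ is conjugate to $\theta(c)$, with $\theta$ special. The conjugation can be absorbed
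into $\theta$. The cycles of $F_4$ show that the weak equations hold in $M(H)=\ZZ^2$. We have a loose
solution, so $t\in D$ by Lemma~\ref{system}.\eop

\paragraph{Proof of Theorem~\ref{four}.}
By Theorem~\ref{fourgap}, an algorithm for these instances would decide membership in $D$.\eop

\paragraph{Proof of Corollary~\ref{size}.}
Suppose that $\beta$ exists. Given four links, list the finitely many diagrams with the required index set
and at most $\beta(c)$ crossings. Compare their sublinks with the four links, using the algorithm for isotopy
of indexed oriented links \cite{Matveev,FMQS}. This decides whether there is an amalgam, contrary to
Theorem~\ref{four}.\eop

\section{Prescribing All Small Sublinks}\label{decksec}
In a deck we cannot choose which sublinks to prescribe. We control what a sublink can detect by adjusting the
lengths of the chains. The chain of a weak equation will be so long that only one component of $T$ fits
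beside it.

Let $Y$ be the 2-complex with one vertex, one loop for each variable of $\Sigma_t$, and one 2-cell for each
equation, attached along its word. Triangulate $Y$ as a simplicial complex. After repeated barycentric
subdivision, every 3-cycle of the 1-skeleton bounds a triangle, and each 2-cell has a closed triangle in its
interior. Choose one such triangle in each 2-cell and call it {\em marked}. The marked triangles are disjoint.
Those of weak equations are called {\em weak}.

Deleting the interiors of the marked triangles leaves a complex $Y^\circ$ that deformation retracts to the
loops. Thus $\pi_1(Y^\circ)$ is free on the variables. The boundary of a marked triangle, suitably oriented,
represents the word of its equation up to conjugacy.

Form $\Lambda$ from the 1-skeleton by dividing each side of a weak triangle into five edges, and every other
1-simplex into four. We use the word {\em triangle} also for the corresponding cycle of $\Lambda$. A labeling of
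$\Lambda$ with trivial holonomy around every unmarked triangle defines a homomorphism on $\pi_1(Y^\circ)$, and
every homomorphism arises in this way.

A cycle with $\ell$ edges accounts for $2\ell$ indices. The counts are as follows.
\begin{itemize}
\item A weak triangle has 30 indices.
\item Any other triangle has at most 26. It has at most one side with five edges, because two such sides with a
common vertex belong to one weak triangle.
\item A cycle that is not a triangle has at least 32 indices.
\item Two distinct triangles have at least five sides and four corners between them, and so at least
$5\cdot7+4=39$ indices.
\end{itemize}
Hence a set of 31 indices contains at most one cycle, and that cycle is a triangle.

The classes are the subdivided 1-simplices and the blocks are the triangles. Condition (\ref{private}) holds
because the complex is simplicial. Put $W_\Delta=W'$ if the triangle $\Delta$ is weak, and $W_\Delta=W$ otherwise.
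If $\Delta$ is the marked triangle of a constant equation $x=c$, let $f_\Delta$ be a regular placement of $\Lambda$
with holonomy $c$ around $\Delta$. For every other triangle let $f_\Delta=f^0$. For each set $S$ of 31 indices define
$$
L_S=\begin{cases}
(T\cup f_\Delta(C))|S & \mbox{if $S$ contains the triangle $\Delta$,}\\
(T\cup f^0(C))|S & \mbox{if $S$ contains no cycle.}
\end{cases}
$$
These links are compatible. If $S\cap S'$ contains a triangle, then $L_S$ and $L_{S'}$ come from the same
placement, and otherwise Lemma~\ref{shrink}(1) applies. So they form a 31-deck. Its index set does not depend on
$t$, and its diagrams can be computed from $t$.

\begin{theorem}\label{deckgap}
If $t\in D$, then the deck $(L_S)$ has an amalgam. If it has an amalgam up to link homotopy, then $t\in D$.
\end{theorem}
\paragraph{Proof.}
Let $t\in D$. A solution of $\Sigma_t$ is a homomorphism $\pi_1(Y^\circ)\to\Pi$. Represent it by a labeling $w$. Around
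each triangle $\Delta$, the holonomies of $w$ and $f_\Delta$ are conjugate in $\pi_1(W_\Delta)$.
Theorem~\ref{sufficient} gives a placement $f$, and we claim that $(T\cup f(C))|S$ is isotopic to $L_S$ for every $S$.

If $S$ contains no cycle, this is Lemma~\ref{shrink}(1). Suppose $S$ contains $\Delta$. If $\Delta$ is not weak, or if
$T\cap S\subseteq H$, then the diffeomorphism of Theorem~\ref{sufficient} fixes $T\cap S$, and Lemma~\ref{shrink}(2)
applies. In the remaining case $S$ consists of the 30 indices of a weak triangle and one component $E_j$. This
component bounds a disk in $\nu$, so it is a split unknot in both links. The other 30 components form isotopic links
by Lemma~\ref{shrink}(2). This proves the claim.

Conversely, let $L$ be an amalgam up to link homotopy. Every set of at most 31 indices lies in a set of exactly 31. An
edge, its ends and $T$ have seven indices, so Theorem~\ref{necessary} gives a labeling $w$ in $M(T)$.

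If $\Delta$ is not weak, then $\Delta$ and $T$ together have at most 30 indices, so $L$ is modeled on $f_\Delta$ over
$(T,\Delta)$. In particular $w$ has trivial holonomy around the unmarked triangles. It therefore defines a homomorphism
$\pi_1(Y^\circ)\to M(T)$, which assigns values to the variables. The marked triangles that are not weak show that these
values satisfy the strong equations, and satisfy the constant equations up to special automorphisms.

If $\Delta$ is weak, then $L$ is modeled on $f^0$ over $(H_a,\Delta)$ and over $(H_b,\Delta)$. So the value of its word
has exponent sum zero in both $a$ and $b$, and the weak equation holds. We have a loose solution, and $t\in D$ by
Lemma~\ref{system}.\eop

\paragraph{Proof of Theorem~\ref{deck}.}
By Theorem~\ref{deckgap}, an algorithm for these decks would decide membership in $D$.\eop

\paragraph{Proof of Theorem~\ref{robust}.}
An amalgam is an amalgam up to $\sim$, and an amalgam up to $\sim$ is an amalgam up to link homotopy. So the instances of
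Theorems~\ref{fourgap} and~\ref{deckgap} have an amalgam up to $\sim$ exactly when $t\in D$. Smooth concordance implies
link homotopy by the theorem of Giffen \cite{Gif} and Goldsmith \cite{Gol79}.\eop

\section{Conclusion}\label{conc}
The families of links that have an amalgam form a recursively enumerable set, since one can search through all diagrams.
Taking $D$ to be the halting set shows that this set is complete among recursively enumerable sets. This determines the
complexity of the {\sc amalgamation problem}.

The exact boundary of undecidability is not settled here. Two prescribed sublinks give a decidable problem and four do not,
which leaves the case of three. Our construction uses three links to impose equations in $\Pi$ and a fourth to impose
equations in $\ZZ^2$. We have not tried to minimize the constant 31, and the least $k$ for which the {\sc $k$-deck problem}
is undecidable lies between 3 and 31.

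The case closest to Brunn's original examples is that of an $(n-1)$-deck on $n$ indices, in which every proper sublink is
prescribed. Our method does not reach it, because the solution of the equations can still be read from our amalgams after
one component is deleted. We do not know whether that case is decidable.

\end{document}
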